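\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator*{\avg}{avg}
\newcommand{\wsf}{\overrightarrow{\mathsf{WSF}}}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Bc}{\mathcal B}
\newcommand{\pk}{\mathsf a}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Self-organization of rotor walk]{Self-organization of rotor walk and the wired spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We release rotor walkers one after another from the origin of $\Zb^d$, $d\ge2$. We show that this deterministic process generates the oriented wired uniform spanning forest from \emph{every} initial configuration: at most times, the frequencies of rotor patterns in a large cube are close to their probabilities under the forest. The time needed is superpolynomial in the side of the cube, and this is sharp. The same statistics appear at the center of the rotor-router aggregate, and the center of the planar single-source sandpile has the statistics of the uniform recurrent sandpile. We also prove that the forest is the only measure that is infinite-step stationary from every vertex when $d\geq3$, and that no such measure exists when $d=2$.
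\end{abstract}

\maketitle

\section{Introduction}

A \emph{rotor walk} on $\Zb^d$ is steered by a \emph{rotor configuration} $\rho$, which assigns to each vertex $x$ a neighbor $\rho(x)$. A walker at $x$ replaces $\rho(x)$ by the next neighbor in a fixed cyclic order, called the \emph{local mechanism} at $x$, and steps to that neighbor. A \emph{transient} walker, one that visits each vertex finitely often, leaves behind a final configuration. A probability measure $\mu$ is \emph{infinite-step stationary from $b$} if, for $\rho$ sampled from $\mu$, the walk from $b$ is a.s.\ transient and its final configuration has law $\mu$.

Let $\wsf$ be the wired uniform spanning forest oriented toward infinity. Chan~\cite{Cha} proved that $\wsf$ is infinite-step stationary from every vertex of $\Zb^d$, $d\ge3$. So the walk preserves the forest once the forest is there. But rotor walk was proposed as a model of \emph{self-organized} criticality~\cite{PDDK96}, and this asks for more.

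\begin{problem}\label{prob}
Does rotor walk generate $\wsf$ from an arbitrary initial configuration? Is $\wsf$ the only infinite-step stationary measure for $d\ge3$? Is there any such measure for $d=2$?
\end{problem}

The last two questions are from \cite[Section~5.1]{Cha}. Our main result answers the first with no randomness at all, in either the rotors or the starting points.

Throughout, $d\ge2$, $B_r:=[-r,r]^d\cap\Zb^d$, $B_\infty:=\Zb^d$, and $\avg$ denotes the uniform average. An \emph{observable} is a $[0,1]$-valued function $\varphi$ of finitely many rotors. We write $\varphi_x$ for its translate by $x$, and $\bar\varphi$ for its mean under $\wsf$. Fix $R\le\infty$, and release walkers one at a time from the origin, each walking until it leaves $B_R$. Let $\rho_n$ be the configuration left by the first $n$ walkers. When $R=\infty$ we assume that the walks in question are transient, so that $\rho_n$ is defined.

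\begin{theorem}\label{thm:main}
For every observable $\varphi$ and $\eps>0$ there is $K=K(d,\varphi,\eps)$ with the following property. Let $r\ge K$, $N\ge r^K$ and $r\le R\le\infty$. Then, for all local mechanisms and every initial configuration,
\begin{align}
\avg_{1\le n\le N}\Big|\avg_{x\in B_r}\varphi_x(\rho_n)-\bar\varphi\Big|&\le\eps,\label{eq:space}\\
\avg_{x\in B_r}\Big|\avg_{1\le n\le N}\varphi_x(\rho_n)-\bar\varphi\Big|&\le\eps.\label{eq:time}
\end{align}
\end{theorem}

In words, most snapshots have the local statistics of $\wsf$, and so does the history of most sites. Exceptional times must be allowed, since for finite $R$ an acyclic initial configuration recurs periodically~\cite{HLM08}. The next theorem shows that for homogeneous initial data there are no exceptional times at high polynomial scales. It also shows that no single exponent $K$ serves all observables.

\begin{theorem}\label{thm:sharp}
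Let $r\le R<\infty$.
\begin{enumerate}
\item Suppose that the mechanisms and initial rotors have a translation-invariant joint law. For every $\varphi$ and $\eps>0$ there is $K$ such that, for each $K'\ge K$ and all large $r$, uniformly in $R$,
\[
\Eb\Big|\avg_{x\in B_r}\varphi_x(\rho_n)-\bar\varphi\Big|\le\eps\qquad\text{for every } n\in[r^K,r^{K'}].
\]
\item Suppose that all vertices have the same mechanism and the same initial rotor direction. For every $K$ there is an observable with $\bar\varphi>0$ such that $\avg_{x\in B_r}\varphi_x(\rho_n)\to0$ as $r\to\infty$, uniformly in $R$ and in $n\le r^K$.
\end{enumerate}
\end{theorem}

Part (i) covers independent uniform rotors. It also covers aligned rotors, for which the expectation is superfluous.

The method applies to two classical growth models. In \emph{rotor-router aggregation}, each of $n$ walkers from the origin stops at the first unoccupied vertex that it visits. Let $\rho_n^{\rm agg}$ be the final rotor configuration. In the \emph{single-source sandpile}, $n$ grains start at the origin, and any vertex with at least $2d$ grains topples by sending one to each neighbor. Let $s_n$ be the final stable configuration, and let $\nu$ be the infinite-volume limit of the uniform measure on recurrent sandpiles~\cite{AJ04}.

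\begin{theorem}\label{thm:growth}
\leavevmode
\begin{enumerate}
\item If the mechanisms and initial rotors have a translation-invariant joint law, then for every observable $\varphi$,
\[
\lim_{\gamma\downarrow0}\ \limsup_{n\to\infty}\ \Eb\Big|\avg_{x\in B_{n^\gamma}}\varphi_x(\rho_n^{\rm agg})-\bar\varphi\Big|=0.
\]
\item If $2\le d\le4$, then for every function $\varphi$ of finitely many heights,
\[
\lim_{\gamma\downarrow0}\ \limsup_{n\to\infty}\ \Big|\avg_{x\in B_{n^\gamma}}\varphi_x(s_n)-\nu(\varphi)\Big|=0.
\]
\end{enumerate}
\end{theorem}

On $\Zb^2$ the mean height under $\nu$ is $17/8$~\cite{PPR11,KW15}. In the sense of (ii), this is therefore the density at the center of the single-source sandpile.

When the starting points are random, no averaging over space or time is needed.

\begin{theorem}\label{thm:random}
Let the walkers start at independent samples from a distribution with full support on $\Zb^d$, discarding those that start outside $B_R$. For every $\varphi$ and $\eps>0$ there is $n_0$ such that $|\Eb\varphi(\rho_n)-\bar\varphi|\le\eps$ for all $n\ge n_0$, all $n_0\le R\le\infty$, all local mechanisms, and every initial configuration.
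\end{theorem}

We can now return to the questions of Chan. The local mechanisms are arbitrary.

\begin{theorem}\label{thm:stationary}
Let $\mu$ be a probability measure on rotor configurations of $\Zb^d$.
\begin{enumerate}
\item If $\mu$ is infinite-step stationary from the origin, then for every observable $\varphi$ we have $\avg_{x\in B_r}|\mu(\varphi_x)-\bar\varphi|\to0$ as $r\to\infty$.
\item Suppose that $\mu$ is infinite-step stationary from every vertex, or that it is translation invariant and infinite-step stationary from the origin. Then $d\ge3$ and $\mu=\wsf$.
\item For $d\ge3$, there are measures other than $\wsf$ that are infinite-step stationary from the origin.
\end{enumerate}
\end{theorem}

This settles the uniqueness question, whether stationarity is required from one vertex or from all. On $\Zb^2$ it leaves open only the case of a measure that is not translation invariant and is stationary from some, but not all, vertices.

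The difficulty in Theorem~\ref{thm:main} is that the process sees at most $N$ configurations, while $B_r$ has exponentially many spanning forests. It cannot mix globally, so we work in a bounded window far from the origin. A conservation law shows that the rotors in the window approximately determine $n$ times a third difference of the Green function, modulo~$1$. These numbers equidistribute in the compact group of functions that are harmonic modulo~$1$. A small ball in that group has Haar measure at most the reciprocal of the number of spanning forests of the window. Hence, up to a factor exponential in the \emph{surface} of the window, no pattern is more frequent than under the uniform forest. Atypical forests are exponentially rare in the \emph{volume}, and the theorem follows.

\subsection{Related work}
On a finite graph with a sink, the sandpile group acts simply transitively on oriented spanning trees by rotor-routing~\cite{PDDK96,HLM08}. Random starting points therefore lead to the uniform spanning tree, after a time that depends on the graph. Theorem~\ref{thm:random} is a local version that is uniform in the volume. On infinite graphs, the papers~\cite{Cha19,Cha} start the walk from $\wsf$. Aligned rotors were studied in~\cite{FGLP14}, and Bou-Rabee and Peres~\cite{BP26} recently proved recurrence and a shape theorem for independent uniform clockwise rotors on $\Zb^2$. The case $d=2$ of Theorem~\ref{thm:stationary} contrasts with the recent theorem of Bou-Rabee~\cite{Bou26} that planar sandpile avalanches are finite.

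Rotor-router aggregates are asymptotically balls~\cite{LP09}, and the single-source sandpile has a weak scaling limit~\cite{PS13}; see~\cite{LP17} for a survey. Those results concern the scale $n^{1/d}$. We know of no earlier identification of uniform forest statistics in a single-source model.

Our conservation law uses the rotor weights of Holroyd and Propp~\cite{HP10}. Functions harmonic modulo~$1$ appear as toppling invariants in~\cite{DRSV95}. The use of third differences of the Green function as summable invariants is due to Schmidt and Verbitskiy~\cite{SV09}; see also~\cite{HJL19}. Lemma~\ref{lem:ball} is a finite form of the equality between the entropy of the group of such functions and that of spanning trees~\cite{LSW90,BP93,Sol98}. Section~\ref{sec:first} is close to known results on Gibbs measures and measures of maximal entropy for unoriented forests~\cite{BP93,Hag95,She06}. We prove the versions that we need. The new steps are the local equidistribution of the single-source orbit and its use to control the frequencies of rotor patterns.

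\subsection{Outline of the paper}
Section~\ref{sec:notation} collects standard facts, and Section~\ref{sec:lemmas} proves the technical lemmas. Theorems~\ref{thm:main}--\ref{thm:growth} are proved in Section~\ref{sec:main}, and Theorems~\ref{thm:random} and~\ref{thm:stationary} in Section~\ref{sec:stationary}. Section~\ref{sec:open} lists open questions.

\section{Notations and definitions}\label{sec:notation}

We write $\Tb:=\Rb/\Zb$ and $e(t):=\exp(2\pi it)$. Let $T_i$ be the shift of functions on $\Zb^d$ by the $i$-th unit vector $\mathbf e_i$. Put $\nabla_i:=T_i-1$ and $\Delta h(x):=\sum_{y\sim x}(h(y)-h(x))$.

\subsection{Rotor walk}
The mechanism at $x$ is a cyclic permutation $\tau_x$ of the neighbors of $x$. Fix an initial configuration $\rho$. For $u:\Zb^d\to\Zb_{\ge0}$, set
\[
N_u(x,y):=\#\{1\le j\le u(x):\tau_x^j(\rho(x))=y\},\qquad I_u(x):=\sum_{y\sim x}N_u(y,x).
\]
Thus $I_u(x)$ counts the arrivals at $x$ when each $y$ has $u(y)$ departures. It is increasing in $u$. Since $|N_u(x,y)-u(x)/2d|<1$ for $x\sim y$,
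\begin{equation}\label{eq:linear}
|I_u-u-\Delta u/2d|\le2d.
\end{equation}
The \emph{odometer} of a sequence of walks counts the departures from each vertex. The following facts are standard; see~\cite{HLM08,FL13}.

\begin{lemma}\label{lem:least}
Let finitely many walkers, $m(x)$ of which start at $x\in B_R$, walk in turn until they leave $B_R$. If $R=\infty$, assume that they are transient. Let $u$ be the odometer.
\begin{enumerate}
\item We have $m+I_u=u$ on $B_R$, and $u\le v$ whenever $v:\Zb^d\to\Zb_{\ge0}$ satisfies $m+I_v\le v$ on $B_R$. In particular, the final configuration $m\cdot\rho$ does not depend on the order of the walkers.
\item No oriented cycle of $m\cdot\rho$ in $B_R$ contains a vertex with $u>0$.
\item If $R=\infty$, the odometers for finite cubes increase pointwise to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation in (i) is conservation of walkers. Suppose that some move takes the number of departures from a vertex $x$ above $v(x)$, and consider the first such move. Before it, $x$ has had at most $m(x)+I_v(x)\le v(x)$ visits and exactly $v(x)$ departures. So there is no walker at $x$, a contradiction.

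For (ii), the final rotor at a vertex with $u>0$ points out of $B_R$ or to a vertex with a later last departure. For (iii), part (i) shows that the finite odometers increase and are at most $u$. Their limit solves the equation in (i) on $\Zb^d$, so it is also at least $u$.
\end{proof}

\subsection{Oriented wired spanning forest}
Let $\Fc_L$ be the set of rotor configurations on $B_L$ with no oriented cycle; rotors may point out of $B_L$. By the matrix-tree theorem, $|\Fc_L|$ is the determinant of $-\Delta$ on $B_L$ with zero boundary values. The measure $\wsf$ is the weak limit of the uniform measures on $\Fc_L$. It exists and is translation invariant for all $d\ge2$, as Lemma~\ref{lem:boundary} also shows. Its trees are one-ended, and there is only one tree when $d\le4$~\cite{Pem91,BLPS01}.

A sandpile $s:B_L\to\{0,\dots,2d-1\}$ is \emph{recurrent} if every nonempty $A\subseteq B_L$ contains a vertex $x$ with at most $s(x)$ neighbors in $A$. The burning bijection~\cite{MD92} maps $\Fc_L$ onto the recurrent sandpiles. Under it, the height at $x$ is a fixed function of the rotor direction at $x$ and the differences $\ell(y)-\ell(x)$, $y\sim x$, where $\ell(y)$ is the length of the oriented path from $y$ to the complement of $B_L$.

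We call a pattern on a cube \emph{admissible} if it is an acyclic rotor configuration or a recurrent sandpile, according to the model. In either case $B_L$ carries $|\Fc_L|$ admissible patterns. For a sandpile observable we put $\bar\varphi:=\nu(\varphi)$.

\subsection{Green functions}
We use the following facts from~\cite[Chapters 4 and 6]{LL10}.

If $h$ is harmonic on $x+B_\ell$ and $|h|\le1$ on $x+B_{\ell+1}$, its differences of order $k$ at $x$ are $O_k(\ell^{-k})$. Hence a locally bounded sequence of rescaled discrete harmonic functions has a subsequence converging locally uniformly to a harmonic function, with all rescaled differences converging to the corresponding derivatives.

Let $\pk$ be the potential kernel, normalized by $\Delta\pk=\delta_0$ and $\pk(0)=0$. For $d\ge3$ it is a constant minus the Green function. If $\Gamma$ is the fundamental solution of the Laplacian on $\Rb^d$, then $\pk(x)=\Gamma(x)+c_d+O(|x|^{-d})$. Its differences of order $k\ge1$ are $O_k((1+|x|)^{2-d-k})$.

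For finite $R$, let $g_R$ be the inverse of $-\Delta$ on $B_R$, extended by zero. If $S_R$ is the first position of simple random walk outside $B_R$, then
\begin{equation}\label{eq:green}
g_R(x,y)=\Eb_y\,\pk(x-S_R)-\pk(x-y),\qquad x\in B_R,\ y\in\Zb^d.
\end{equation}
Also $\sum_yg_R(x,y)\le CR^2$, and $g_R(x,0)\ge c_\delta R^{2-d}$ on $B_{(1-\delta)R}$. We set $g_\infty(x,y):=-\pk(x-y)$.

\section{Proof of the technical lemmas}\label{sec:lemmas}

\subsection{Atypical forests are rare}\label{sec:first}
Let $D\supseteq B_L$ be finite, and let $\zeta$ be a rotor configuration on $D\setminus B_L$. A configuration $\alpha$ on $B_L$ is \emph{compatible} with $\zeta$ if no oriented cycle of $\alpha\cup\zeta$ meets $B_L$. When such an $\alpha$ exists, let $\Pb_L^\zeta$ be the uniform measure on compatible configurations.

\begin{lemma}\label{lem:boundary}
For every observable $\varphi$, we have $\Pb_L^\zeta(\varphi)\to\bar\varphi$ as $L\to\infty$, uniformly in $D$ and $\zeta$. For distinct $x_1,\dots,x_k$ and neighbors $y_i\sim x_i$,
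\begin{equation}\label{eq:det}
\wsf[\rho(x_i)=y_i\text{ for all }i]=\det\big[\pk(y_i-x_j)-\pk(x_i-x_j)\big]_{i,j\le k}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\hat y:=y$ for $y\in B_L$. For other $y$, let $\hat y$ be the first vertex of $B_L$ on the $\zeta$-path from $y$, or a cemetery $\dagger$ if there is none. Let $M$ be the matrix indexed by $B_L$ whose row $x$ is $\sum_{y\sim x}(\delta_x-\delta_{\hat y})$, where $\delta_\dagger=0$. Expand $\det M$ by linearity in each row. The term indexed by a configuration $\alpha$ is $1$ if $\alpha$ is compatible, and $0$ otherwise. So $M$ has an inverse $g$. Prescribing $\alpha(x_i)=y_i$ replaces row $x_i$ by a single summand. For large $L$ this gives
\[
\Pb_L^\zeta[\alpha(x_i)=y_i\text{ for all }i]=\det\big[A_{x_j}(y_i)-A_{x_j}(x_i)\big],\qquad A_x(y):=g(x,x)-g(y,x).
\]

Now $2d\,g$ is the Green function of the killed Markov chain that jumps from $x$ to $\hat y$ for a uniform neighbor $y$. Hence $A_x\ge0$. Moreover $A_x(x)=0$ and $\Delta A_x=\delta_x$ on $B_{L-1}$. Therefore $A_x(z)\le2dA_x(y)+1$ for $z\sim y\in B_{L-1}$, and $A_x$ is locally bounded uniformly in $L,D,\zeta$.

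Let $A$ be any subsequential limit of $A_x$ as $L\to\infty$. Then $h:=A-\pk(\cdot-x)$ is harmonic on $\Zb^d$, vanishes at $x$, and satisfies $h(y)\ge-C_x\log(2+|y|)$. Harnack's inequality gives $\max_{B_\ell}|h|=O(\log\ell)$, and the difference estimate then gives $h=0$. Thus $A_x\to\pk(\cdot-x)$ pointwise, uniformly in $D$ and $\zeta$. The case $D=B_L$ identifies the limit measure as $\wsf$.
\end{proof}

\begin{lemma}\label{lem:rare}
Let $\varphi$ be an observable depending only on $B_{\ell_0}$, for rotors with $d\ge2$ or for sandpiles with $2\le d\le4$. For every $\eps>0$ there is $c>0$ such that, for all large $L$ and every $w:B_L\to[-1,1]$, at most $\exp(-cL^d)|\Fc_L|$ admissible patterns $\alpha$ on $B_L$ satisfy
\[
\Big|\avg_{y\in B_{L-\ell_0}}w(y)\big(\varphi_y(\alpha)-\bar\varphi\big)\Big|>\eps.
\]
\end{lemma}

\begin{proof}
First consider rotors, and let $\alpha$ be uniform on $\Fc_L$. Choose $\ell\ge\ell_0$ so that $|\Pb^\zeta_\ell(\varphi)-\bar\varphi|\le\eps/3$ for all $\zeta$. The vertices outside $B_{L-\ell}$ contribute $o(1)$ to the average. Split $B_{L-\ell}$ into residue classes modulo $(2\ell+1)\Zb^d$. Within one class the cubes $y+B_\ell$ are disjoint, and we reveal them one at a time. Given all rotors outside $y+B_\ell$, the mean of $\varphi_y(\alpha)$ is within $\eps/3$ of $\bar\varphi$. The same is therefore true given the earlier cubes. By Azuma's inequality, the weighted average over the class exceeds $2\eps/3$ in absolute value with probability at most $2\exp(-c'L^d)$. A union bound over the classes proves the claim.

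Now let $s$ be the sandpile associated with $\alpha$ by the burning bijection. Let $\chi$ be the indicator that the oriented paths from the vertices of $B_{\ell_0+1}$ do not all merge before leaving $B_\ell$. When $\chi=0$, the rotors in $B_\ell$ determine $\varphi(s)$. Call this value $\psi$, and set $\psi:=0$ when $\chi=1$. Then
\[
|\varphi_y(s)-\psi_y(\alpha)|\le\chi_y(\alpha)\quad(y\in B_{L-\ell}),\qquad|\bar\varphi-\bar\psi|\le\bar\chi.
\]
Since $\wsf$ is connected for $d\le4$, we can choose $\ell$ with $\bar\chi\le\eps/8$. Apply the rotor case with tolerance $\eps/4$, to $\psi$ with weight $w$ and to $\chi$ with weight $1$.
\end{proof}

\subsection{A conservation law}
Given $h:\Zb^d\to\Rb$, define $\kappa_y^h$ on the neighbors of $y$ by
\[
\kappa^h_y(\tau_yz)-\kappa^h_y(z)=h(\tau_yz)-h(y)-\frac{\Delta h(y)}{2d},\qquad\sum_{z\sim y}\kappa_y^h(z)=0.
\]
This is consistent because the increments sum to zero around the cycle $\tau_y$. The function $\kappa^h_y$ is linear in $h$, and $|\kappa_y^h|\le C\max_{z\sim y}|h(z)-h(y)|$. For summable $h$, the series
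\[
W^h(\rho):=\sum_y\kappa^h_y(\rho(y))
\]
converges uniformly, so $W^h$ is continuous in the product topology. Suppose that finitely many moves, with odometer $u$, change the rotors from $\rho$ to $\rho'$ and the numbers of walkers at the vertices from $m$ to $m'$. Summing over the moves gives the identity of Holroyd and Propp~\cite{HP10},
\begin{equation}\label{eq:HP}
\sum_yh(y)\big(m'(y)-m(y)\big)=\frac1{2d}\sum_yu(y)\Delta h(y)+W^h(\rho')-W^h(\rho).
\end{equation}
For a sandpile $s$ we put $W^h(s):=-\sum_yh(y)s(y)$.

We treat three models together. The symbol $\eta_n$ denotes $\rho_n$ with $r\le R<\infty$, or $\rho_n^{\rm agg}$, or $s_n$. In the two growth models we set $R=\infty$. The odometer of a sandpile counts topplings.

\begin{lemma}\label{lem:admissible}
Fix $\delta>0$. For large $r$ and all $n\ge r^{d+1}$, the odometer is positive on $B_{(1-\delta)r}$, and $\eta_n$ is admissible on every cube inside $B_{(1-\delta)r}$.
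\end{lemma}

\begin{proof}
In each model $\Delta u\le C-n\delta_0$ on $B_r$. For rotors this follows from \eqref{eq:linear}, and for sandpiles from $s_n=n\delta_0+\Delta u$. Since $u\ge0$, the minimum principle gives $u(x)\ge ng_r(x,0)-Cr^2$. This is positive on $B_{(1-\delta)r}$ for large $r$.

Admissibility of $\rho_n$ now follows from Lemma~\ref{lem:least}(ii). Suppose that $\rho_n^{\rm agg}$ has a cycle on which $u>0$. The last departure from a vertex of this cycle leads to another of its vertices. That vertex has had a departure and so is occupied. The walker must then move again, a contradiction. For $s_n$, take in any nonempty set $A$ of toppled vertices the one whose last toppling is earliest. It later receives a grain from each of its neighbors in $A$.
\end{proof}

For an integer $k\ge3$, define
\[
h_x^R(y):=2d\,\nabla_1^kg_R(x,y),\qquad\Theta_x:=W^{h^\infty_x},
\]
where the differences act on $x$. We have $|h_x^\infty(y)|\le C_k(1+|x-y|)^{-d-1}$. We take $k=3$ everywhere except in the proof of Theorem~\ref{thm:sharp}(ii).

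\begin{lemma}\label{lem:phase}
Fix $\delta>0$ and $k\ge3$. For $x\in B_{(1-\delta)r}$,
\[
\Theta_x(\eta_0)-\Theta_x(\eta_n)\equiv n\,h^R_x(0)+O_{\delta,k}(1/r)\pmod1,
\]
uniformly in $R$, $n$, the mechanisms and the initial rotors. In the case of aggregation we assume $n\ge r^{d+1}$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. The function $\Delta h_x^R$ takes values in $2d\Zb$ on $B_R$, so the odometer term in \eqref{eq:HP} is an integer when $h=h_x^R$.

For $\rho_n$, the walkers stop where $h_x^R=0$. Hence $W^{h_x^R}(\rho_0)-W^{h_x^R}(\rho_n)\equiv nh_x^R(0)$. Only rotors in $B_R$ contribute to this difference. By \eqref{eq:green}, $|h_x^R-h_x^\infty|\le C_k(\delta R)^{-d-1}$ everywhere. Replacing $h^R_x$ by $h^\infty_x$ on the left therefore costs $O_{\delta,k}(1/R)$.

For aggregation, the error term is the sum of $h_x^\infty$ over the occupied set. The sum of $h^\infty_x$ over $\Zb^d$ is zero, by telescoping along lines parallel to $\mathbf e_1$. By Lemma~\ref{lem:admissible}, the occupied set contains $B_{(1-\delta/2)r}$. So the error is $O_{\delta,k}(1/r)$.

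For sandpiles, pairing $s_n=n\delta_0+\Delta u$ with $h^\infty_x$ gives the congruence exactly.
\end{proof}

We will also need to know that such quantities are nontrivial.

\begin{lemma}\label{lem:nonconstant}
Let $h$ be summable with infinite support, and suppose that $\Delta h$ takes values in $2d\Zb$. Then $W^h$ modulo $1$ is not a.s.\ constant under $\wsf$.
\end{lemma}

\begin{proof}
Since $h$ tends to zero and has infinite support, it is not constant modulo $1$. Choose $y\sim z$ with $h(z)-h(y)\notin\Zb$. One-ended trees have leaves, so by translation invariance there is positive probability that no rotor points to $y$. On this event the rotor at $y$ is uniform given all other rotors, since this holds in finite volume. Turning it from $\tau_y^{-1}z$ to $z$ changes $W^h$ by $h(z)-h(y)$ modulo $1$.
\end{proof}

If $Q$ is a nonzero Laurent polynomial in $T_1$ alone, then $Q\pk$ has infinite support. Indeed, its Laplacian is supported on a line. The Laplacian of a nonzero finitely supported function is not, as one sees at the points of the support with extreme second coordinate.

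\subsection{Equidistribution}
Consider the compact group
\[
X_L:=\{\theta\in\Tb^{B_L}:\Delta\theta=0\text{ on }B_{L-1}\}.
\]
Its characters are $\theta\mapsto e(\sum_yf(y)\theta(y))$ with $f\in\Zb^{B_L}$. A \emph{small ball} is a closed ball of radius $1/(10d)$ in the sup metric on $\Tb^{B_L}$.

\begin{lemma}\label{lem:ball}
For each $L\ge1$ there are $\beta>0$ and a finite set $\mathcal E$ of nontrivial characters of $X_L$ with the following property. If a probability measure on $X_L$ has Fourier coefficients of modulus at most $\beta$ on $\mathcal E$, then it gives each small ball mass at most $2/|\Fc_{L-1}|$.
\end{lemma}

\begin{proof}
The elements of $X_L$ that vanish off $B_{L-1}$ form a subgroup. It is the kernel of the Dirichlet Laplacian on $\Tb^{B_{L-1}}$, so it has order $|\Fc_{L-1}|$. Suppose that one of its elements has a real lift of sup norm less than $1/(4d)$. On $B_{L-1}$, the Laplacian of the lift is an integer of modulus less than $1$. The lift is thus harmonic with zero boundary values, and it vanishes.

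It follows that the translates by this subgroup of any closed ball of radius $1/(9d)$ are disjoint. Such a ball has Haar measure at most $1/|\Fc_{L-1}|$ in $X_L$. If the lemma failed, there would be measures converging weakly to Haar measure, and small balls with convergent centers to which they give mass more than $2/|\Fc_{L-1}|$. These balls eventually lie in one closed ball of radius $1/(9d)$, contradicting the portmanteau theorem.
\end{proof}

We apply this to the vectors
\[
V_{x,n}:=\big(n\,h^R_{x+y}(0)\bmod1\big)_{y\in B_L}.
\]
Write $G:=g_R(\cdot,0)$, which is harmonic on $B_R\setminus\{0\}$. Then $V_{x,n}\in X_L$ whenever $x+B_{L+3}\subseteq B_R\setminus\{0\}$. Identify $f\in\Zb^{B_L}$ with the element $\sum_yf(y)T_1^{y_1}\cdots T_d^{y_d}$ of the ring $\mathcal A:=\Rb[T_1^{\pm1},\dots,T_d^{\pm1}]$. The character $f$ takes at $V_{x,n}$ the value
\[
e\big(n\,FG(x)\big),\qquad F:=2d\,f\,\nabla_1^3.
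\]
The next lemma shows that $FG$ decays at an exact polynomial rate. Put $U:=(-1,1)^d\setminus\{0\}$, which is connected.

\begin{lemma}\label{lem:profile}
Let $f$ define a nontrivial character of $X_L$. There is an integer $p=p(f)\ge1$ with the following property. Every sequence of pairs $r\le R\le\infty$ with $r\to\infty$ has a subsequence along which, for every $j\ge0$,
\[
r^{p+j}\,\nabla_1^jFG(\lfloor rz\rfloor)\longrightarrow\Phi_j(z)
\]
locally uniformly on $U$, where $\Phi_j$ is real analytic and nonconstant.
\end{lemma}

\begin{proof}
We first show that $\Delta$ does not divide $F$ in $\mathcal A$. Suppose that $f=\Delta q$ with $q$ finitely supported. Looking at points of the support of $q$ with extreme coordinates shows that $q$ is supported in $B_{L-1}$. If $q$ had a noninteger value, then taking such a point $y$ with $y_1$ maximal would give $f(y+\mathbf e_1)\notin\Zb$. Thus $q\in\Zb^{B_{L-1}}$, and the character $f$ is trivial. So $\Delta$ does not divide $f$. It does not divide $\nabla_1$ either.

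Next, $\Delta$ is irreducible. Indeed, $T_1\Delta=T_1^2+bT_1+1$ with $b=\sum_{i\ge2}(T_i+T_i^{-1})-2d$. A nontrivial factorization would have the form $(T_1-v)(T_1-v^{-1})$, with $v$ a scalar multiple of a monomial in the other variables. This is impossible because $b$ has at least three terms. As $\mathcal A$ has unique factorization, $\Delta$ is prime and does not divide $F$.

Let $\mathcal I$ be the ideal generated by $\nabla_1,\dots,\nabla_d$. Krull's intersection theorem in the Noetherian domain $\mathcal A/(\Delta)$ gives $\bigcap_m(\mathcal I^m+(\Delta))=(\Delta)$. So there is a largest $m$ with $F\in\mathcal I^m+(\Delta)$, and $m\ge3$. Write
\begin{equation}\label{eq:division}
F=\Delta q+P(\nabla_1,\dots,\nabla_d)+E,
\end{equation}
where $q\in\mathcal A$, $P$ is homogeneous of degree $m$, and $E\in\mathcal I^{m+1}$. Since $\Delta\equiv\sum_i\nabla_i^2$ modulo $\mathcal I^3$, maximality of $m$ implies that $|\xi|^2$ does not divide $P(\xi)$. Set $p:=d-2+m$.

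By \eqref{eq:green}, the function $G+\pk$ is harmonic on $B_r$, with first differences $O_\delta(r^{1-d})$ on $B_{(1-\delta)r}$. Hence, along a subsequence and for suitable constants $c_r$,
\[
r^{d-2}\big(G(\lfloor rz\rfloor)-c_r\big)\longrightarrow H(z)-\Gamma(z)\quad\text{on }U,
\]
where $H$ is harmonic on all of $(-1,1)^d$. All rescaled differences converge too. In \eqref{eq:division}, the first term annihilates $G$ away from the origin and the boundary, and the last term is of higher order. So the stated limit holds with
\[
\Phi_j=Q_j(\partial)(H-\Gamma),\qquad Q_j(\xi):=\xi_1^jP(\xi).
\]

If $Q_j(\partial)\Gamma$ vanished off the origin, it would equal $S(\partial)\delta_0$ as a distribution, for some polynomial $S$. Taking Laplacians would give $Q_j=|\xi|^2S$. This is impossible, as $|\xi|^2$ is coprime to $\xi_1$ and does not divide $P$. Thus $Q_j(\partial)\Gamma$ is a nonzero homogeneous function of negative degree. The harmonic function $\Phi_j$ is therefore unbounded near the origin, and in particular nonconstant.
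\end{proof}

\begin{lemma}\label{lem:weyl}
Let $f$ and $p$ be as in Lemma~\ref{lem:profile}, and fix $K'$. As $r\to\infty$, uniformly in $r\le R\le\infty$:
\begin{enumerate}
\item $\displaystyle\avg_{x\in B_r}\Big|\avg_{1\le n\le N}e(nFG(x))\Big|\to0$, uniformly in $N\ge r^{p+1}$;
\item $\displaystyle\avg_{x\in B_r}e(nFG(x))\to0$, uniformly in $r^{p+1}\le n\le r^{K'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to take an arbitrary sequence of parameters and prove convergence along the subsequence from Lemma~\ref{lem:profile}.

For (i), we have $\Phi_0(z)\ne0$ for almost every $z$. For such $z$, the number $t:=FG(\lfloor rz\rfloor)$ satisfies $t\to0$ and $N|t|\to\infty$. The inner average is a geometric sum of size $O(1/(N|t|))$, and bounded convergence applies.

For (ii) we use van der Corput's differencing method. Set
\[
\lambda:=nr^{-p},\qquad j:=\lceil2K'\rceil,\qquad s:=\lfloor r\lambda^{-1/j}\rfloor.
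\]
Since $r\le\lambda\le r^{K'}$, we have $s\to\infty$, $s=o(r)$, and $\lambda(s/r)^j\to1$. For a function $\omega$ of modulus one, put $D_t\omega(x):=\omega(x+ts\mathbf e_1)\overline{\omega(x)}$. Fix an integer $M$. Shifting $B_r$ by $ts\mathbf e_1$ with $|t|\le M$ changes averages by $o(1)$. Averaging over the shifts $1\le t\le M$ and applying Cauchy--Schwarz gives
\[
\Big|\avg_{B_r}\omega\Big|^2\le\avg_{1\le t,t'\le M}\Big|\avg_{B_r}D_{t-t'}\omega\Big|+o(1).
\]
Iterating $j$ times with Jensen's inequality,
\[
\Big|\avg_{B_r}\omega\Big|^{2^j}\le\Eb\Big|\avg_{B_r}D_{t_1}\cdots D_{t_j}\omega\Big|+o(1),
\]
where the $t_i$ are independent, and each is a difference of two independent uniform elements of $\{1,\dots,M\}$.

Take $\omega=e(nFG)$. The quantity $\prod_i(T_1^{t_is}-1)FG(x)$ is the sign of $t_1\cdots t_j$ times a sum of $|t_1\cdots t_j|s^j$ values of $\nabla_1^jFG$, all taken within distance $o(r)$ of $x$. By Lemma~\ref{lem:profile} and the choice of $s$,
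\[
D_{t_1}\cdots D_{t_j}\omega(\lfloor rz\rfloor)\longrightarrow e\big(t_1\cdots t_j\Phi_j(z)\big),\qquad z\in U.
\]
Therefore
\[
\limsup\Big|\avg_{B_r}\omega\Big|^{2^j}\le\Eb\Big|2^{-d}\int_Ue\big(t_1\cdots t_j\Phi_j(z)\big)\,dz\Big|.
\]
The gradient of $\Phi_j$ is nonzero almost everywhere, so the image of Lebesgue measure under $\Phi_j$ is absolutely continuous. As $M\to\infty$, $|t_1\cdots t_j|\to\infty$ in probability. The right side then tends to zero by the Riemann--Lebesgue lemma.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:sharp} and~\ref{thm:growth}}\label{sec:main}

We begin with a reduction common to the three models. Fix $\eps>0$ and an observable $\varphi$ depending only on $B_{\ell_0}$. Choose $J=J(d)$ so that, for $k=3$, the vertices outside $x+B_J$ contribute at most $1/(40d)$ in absolute value to $\Theta_x$, for all configurations and mechanisms.

Let $L':=L+J$, with $L$ to be chosen. For a weight $w:\Zb^d\to[-1,1]$, put
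\[
Y_x(\eta):=\avg_{y\in x+B_{L'-\ell_0}}w(y)\big(\varphi_y(\eta)-\bar\varphi\big).
\]
This depends only on the restriction of $\eta$ to $x+B_{L'}$, and $|Y_x|\le1$. Moreover,
\begin{equation}\label{eq:blocks}
\Big|\avg_{x\in B_r}w(x)\big(\varphi_x(\eta)-\bar\varphi\big)\Big|\le\avg_{x\in B_r}|Y_x(\eta)|+O(L'/r).
\end{equation}
The restriction of an acyclic configuration is acyclic. So by Lemma~\ref{lem:rare}, the number of admissible patterns on $x+B_{L'}$ with $|Y_x|>\eps$ is at most
\[
\exp(-cL^d)\,|\Fc_{L'}|\le\exp(-cL^d)\,(2d)^{|B_{L'}\setminus B_{L-1}|}\,|\Fc_{L-1}|.
\]
Since $|B_{L'}\setminus B_{L-1}|=O(L^{d-1})$, we can fix $L$, independently of $w$, so that this is at most $\eps|\Fc_{L-1}|$.

Take $\mathcal E$ and $\beta$ from Lemma~\ref{lem:ball}. Let $K\ge d+2$ be at least $p(f)+1$ for every $f\in\mathcal E$. Finally, choose $\delta>0$ so that
\[
B^\circ:=B_{(1-\delta)r}\setminus B_{\delta r}
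\]
omits at most a fraction $\min(\eps,\beta/4)$ of $B_r$ for large $r$.

Let $r$ be large, $n\ge r^{d+1}$, and $x\in B^\circ$. By Lemma~\ref{lem:admissible}, the pattern of $\eta_n$ on $x+B_{L'}$ is admissible. Apply Lemma~\ref{lem:phase} at each point of $x+B_L$, and truncate both series at distance $J$. This places $V_{x,n}$ in a small ball whose center is determined by the mechanisms, $\eta_0$ and $\eta_n$ on $x+B_{L'}$. Consequently,
\begin{equation}\label{eq:key}
|Y_x(\eta_n)|>\eps\quad\Longrightarrow\quad V_{x,n}\in\Bc_x,
\end{equation}
where $\Bc_x$ is a union of at most $\eps|\Fc_{L-1}|$ small balls. The set $\Bc_x$ does not depend on $n$. It is a function of the weights, mechanisms and initial configuration as seen from $x$. Any measure satisfying the hypothesis of Lemma~\ref{lem:ball} gives it mass at most $2\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:least}(iii), we may assume that $R$ is finite. Let $N\ge r^K$, and let $n$ be uniform on $\{1,\dots,N\}$. Then $\Pb[n<r^{d+1}]\le1/r$. By Lemma~\ref{lem:weyl}(i) and Markov's inequality, the law of $V_{x,n}$ satisfies the hypothesis of Lemma~\ref{lem:ball} for all but $o(r^d)$ vertices $x\in B^\circ$. For those that do, \eqref{eq:key} gives $\Eb|Y_x(\rho_n)|\le3\eps+1/r$. By \eqref{eq:blocks},
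\[
\avg_{1\le n\le N}\Big|\avg_{x\in B_r}w(x)\big(\varphi_x(\rho_n)-\bar\varphi\big)\Big|\le4\eps+o(1)
\]
as $r\to\infty$. The bound is uniform in $w$, $N$, $R$, the mechanisms and the initial configuration. Replace $\eps$ by $\eps/5$, and enlarge $K$ to absorb the $o(1)$ term. Then $w=1$ gives \eqref{eq:space}. Taking $w(x)$ to be the sign of $\avg_n\varphi_x(\rho_n)-\bar\varphi$ gives \eqref{eq:time}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(i)} and Theorem~\ref{thm:growth}]
Take $w=1$ and fix $n\in[r^K,r^{K'}]$. Let $x$ be uniform on $B^\circ$ and independent of the initial data. By Lemma~\ref{lem:weyl}(ii) and the choice of $\delta$, the law of $V_{x,n}$ satisfies the hypothesis of Lemma~\ref{lem:ball} for large $r$. By translation invariance, the initial data as seen from $x$ are independent of $x$; for the sandpile this is trivial, as $s_0=0$. Hence $\Bc_x$ is independent of $V_{x,n}$, and $\Pb[V_{x,n}\in\Bc_x]\le2\eps$. Now \eqref{eq:blocks} and \eqref{eq:key} give
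\[
\Eb\Big|\avg_{x\in B_r}\varphi_x(\eta_n)-\bar\varphi\Big|\le4\eps+o(1)
\]
in all three models. This proves Theorem~\ref{thm:sharp}(i). For Theorem~\ref{thm:growth}, rescale $\varphi$ to take values in $[0,1]$, and take $\gamma\le1/K$, $r=\lfloor n^\gamma\rfloor$ and $K'=2/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(ii)}]
Here $K$ is given. Define $h^R_x$ and $\Theta_x$ using an integer $k>\max(K,2)$. Since the mechanisms agree, $\Theta_x$ is the translate of $\Theta_0$ by $x$. Since the initial rotors agree, $\theta:=\Theta_x(\rho_0)$ does not depend on $x$. By Lemma~\ref{lem:nonconstant} and continuity, there is a cylinder event of positive $\wsf$-probability on which $\Theta_0$ stays a positive distance from $\theta$ in $\Tb$. Let $\varphi$ be its indicator.

Fix any $\delta>0$. For $n\le r^K$ and $x\in B_{(1-\delta)r}\setminus B_{\delta r}$, formula \eqref{eq:green} gives $nh_x^R(0)=O_{\delta,k}(r^{K+2-d-k})=o(1)$. By Lemma~\ref{lem:phase}, $\Theta_x(\rho_n)\to\theta$ in $\Tb$ uniformly. So for large $r$, we have $\varphi_x(\rho_n)=0$ at all these $x$. Let $\delta\downarrow0$.
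\end{proof}

\section{Proof of Theorems~\ref{thm:random} and~\ref{thm:stationary}}\label{sec:stationary}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Lemma~\ref{lem:boundary}, fix $L$ so that $\varphi$ depends only on $B_L$ and $|\Pb_L^\zeta(\varphi)-\bar\varphi|\le\eps/2$ for all $\zeta$. By Lemma~\ref{lem:least}(iii) and bounded convergence, we may assume $L<R<\infty$. We write configurations on $B_R$ as pairs $(\alpha,\zeta)$, where $\alpha$ is the restriction to $B_L$.

Given $\alpha$ and $\alpha'$, let $v(x)\in\{0,\dots,2d-1\}$ be the number of turns that take $\alpha(x)$ to $\alpha'(x)$, with $v=0$ off $B_L$. Let $q(x)$ be $v(x)$ minus the number of walkers that these turns send to $x$. Then $q$ is supported in $B_{L+1}$, $|q|\le2d$, and $\sum_xq(x)=0$. We claim that, if $\alpha'$ is compatible with $\zeta$ and $m+q\ge0$, then
\begin{equation}\label{eq:surgery}
m\cdot\rho=(\alpha,\zeta)\quad\Longrightarrow\quad(m+q)\cdot\rho=(\alpha',\zeta).
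\end{equation}

Let $u$ and $u'$ be the odometers of $m$ and $m+q$. We have $m+q+I_{u+v}=u+v$ on $B_R$, so $u'\le u+v$ by Lemma~\ref{lem:least}(i). The nonnegative flow $N_{u+v}-N_{u'}$ has equal inflow and outflow at each vertex of $B_R$. None of it enters $B_R$ from outside, so none of it leaves. If its outflow at $x$ is positive, it uses the last of the $(u+v)(x)$ exits from $x$, which is the rotor of $(\alpha',\zeta)$ at $x$. So if $u'\ne u+v$, then $(\alpha',\zeta)$ has a cycle on which $u+v>u'$. By compatibility this cycle avoids $B_L$. It is then a cycle of $m\cdot\rho$ on which $u>0$, contrary to Lemma~\ref{lem:least}(ii). This proves \eqref{eq:surgery}.

Let $M_n(x)$ count how many of the first $n$ walkers start at $x$. For fixed $y\ne z$, the total variation distance between $M_n$ and $M_n+\delta_y-\delta_z$ tends to zero. Indeed, given the coordinates other than $y$ and $z$, the variable $M_n(y)$ is binomial with a fixed parameter in $(0,1)$, and its number of trials tends to infinity in probability. By the triangle inequality, the distance between $M_n$ and $M_n+q$ is at most some $\eps_n\to0$, uniformly in the finitely many possible $q$.

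Let $\pi_n$ be the law of $\rho_n=M_n\cdot\rho$ on $B_R$. By \eqref{eq:surgery}, for each pair $\alpha,\alpha'$,
\[
\sum_\zeta\big(\pi_n(\alpha,\zeta)-\pi_n(\alpha',\zeta)\big)_+\le\sum_m\big(\Pb[M_n=m]-\Pb[M_n=m+q]\big)_+\le\eps_n,
\]
where the first sum is over $\zeta$ compatible with both. With probability tending to one, $M_n>0$ on $B_L$. In that case the two parts of $\rho_n$ are compatible, by Lemma~\ref{lem:least}(ii). Summing over the finitely many pairs $\alpha,\alpha'$ shows that the law of $\rho_n$ on $B_L$ is within $o(1)$, in total variation, of a mixture of the measures $\Pb_L^\zeta$. The error is uniform in $R$, the mechanisms and $\rho$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
(i) If $\rho_0$ has law $\mu$, then all successive walks from the origin are a.s.\ transient, and every $\rho_n$ has law $\mu$. Take expectations in \eqref{eq:time} with $R=\infty$.

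(ii) If $\mu$ is stationary from every vertex, it is preserved by walkers with independent random starting points. Theorem~\ref{thm:random} then gives $\mu=\wsf$. In the translation-invariant case, (i) gives the same conclusion. It remains to exclude $d=2$.

Suppose that $d=2$. For $t>1$ let $h:=(t-\pk)_+$. This function is supported in $B_{\exp(Ct)}$. It satisfies $h(0)=t$, $\Delta h(0)=-1$, and $\Delta h\ge0$ elsewhere. Let $u$ be the odometer of $n$ walkers from the origin. Only finitely many of their moves contribute to \eqref{eq:HP}, which gives
\begin{equation}\label{eq:plane}
u(0)/4\ge nt+W^h(\rho_n)-W^h(\rho_0).
\end{equation}
By \eqref{eq:det}, for $y\ne y'$ the events $\{\rho(y)=z\}$ and $\{\rho(y')=z'\}$ have covariance
\[
-\big(\pk(z-y')-\pk(y-y')\big)\big(\pk(z'-y)-\pk(y'-y)\big)=O(|y-y'|^{-2}).
\]
Also $|\kappa^h_y|\le C/(1+|y|)$. So under $\wsf$,
\[
\operatorname{Var}W^h\le C\sum_{y,y'\in B_{\exp(Ct)}}\frac{1}{(1+|y|)(1+|y'|)(1+|y-y'|)^2}\le C_0t^2,
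\]
where the last step uses $2ab\le a^2+b^2$ on the first two factors. Both $\rho_0$ and $\rho_n$ have law $\wsf$. By \eqref{eq:plane} and Chebyshev's inequality,
\[
\Pb[u(0)<2nt]\le16C_0/n^2.
\]
Fix $n$ so that the right side is at most $1/2$, and let $t\to\infty$. This contradicts the a.s.\ finiteness of $u(0)$.

(iii) Let $h:=2d(T_1-T_1^{-1})^3\pk$. It satisfies the hypotheses of Lemma~\ref{lem:nonconstant}, and $h(0)=0$ by reflection symmetry. Apply \eqref{eq:HP} to the first $t$ steps of a transient walk from the origin, and let $t\to\infty$. Since $h$ vanishes at infinity and $W^h$ is continuous, the initial and final configurations have the same value of $W^h$ modulo $1$. By Lemma~\ref{lem:nonconstant}, some event determined by this value has $\wsf$-probability strictly between $0$ and $1$. For $d\ge3$, $\wsf$ is infinite-step stationary from the origin~\cite{Cha}. Conditioning it on this invariant event gives a different measure with the same property.
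\end{proof}

\section{Concluding remarks}\label{sec:open}

\subsection{} Is there a measure on rotor configurations of $\Zb^2$ that is infinite-step stationary from the origin? By Theorem~\ref{thm:stationary}, it could not be translation invariant, yet it would resemble the uniform spanning tree near most distant vertices.

\subsection{} Our arguments use compactness and give no explicit bound on $K(d,\varphi,\eps)$. What is its true order? For aligned initial rotors and fixed $\gamma$, do the pattern frequencies of $\rho_n^{\rm agg}$ in $B_{n^\gamma}$ converge as $n\to\infty$?

\subsection{} Theorem~\ref{thm:main} describes the rotors left by many walkers. It does not decide whether a single walker in independent uniform rotors is transient on $\Zb^3$, and it does not determine the escape rate asked for in \cite[Section~5.3]{Cha}.

\begin{thebibliography}{PDDK96}

\bibitem[AJ04]{AJ04} S.~R. Athreya and A.~A. J\'arai, \emph{Infinite volume limit for the stationary distribution of Abelian sandpile models}, Comm. Math. Phys. \textbf{249} (2004).

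\bibitem[BLPS01]{BLPS01} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm, \emph{Uniform spanning forests}, Ann. Probab. \textbf{29} (2001).

\bibitem[Bou26]{Bou26} A.~Bou-Rabee, \emph{Sandpile avalanches in two dimensions are finite}, arXiv:2610.13940.

\bibitem[BP26]{BP26} A.~Bou-Rabee and Y.~Peres, \emph{Eulerian walkers on $\Zb^2$ have range exponent $2/3$}, arXiv:2608.23545.

\bibitem[BP93]{BP93} R.~Burton and R.~Pemantle, \emph{Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances}, Ann. Probab. \textbf{21} (1993).

\bibitem[Cha]{Cha} S.~H. Chan, \emph{Infinite-step stationarity of rotor walk and the wired spanning forest}, arXiv:1909.13195.

\bibitem[Cha19]{Cha19} S.~H. Chan, \emph{Rotor walks on transient graphs and the wired spanning forest}, SIAM J. Discrete Math. \textbf{33} (2019).

\bibitem[DRSV95]{DRSV95} D.~Dhar, P.~Ruelle, S.~Sen, and D.-N. Verma, \emph{Algebraic aspects of Abelian sandpile models}, J. Phys. A \textbf{28} (1995).

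\bibitem[FGLP14]{FGLP14} L.~Florescu, S.~Ganguly, L.~Levine, and Y.~Peres, \emph{Escape rates for rotor walks in $\Zb^d$}, SIAM J. Discrete Math. \textbf{28} (2014).

\bibitem[FL13]{FL13} T.~Friedrich and L.~Levine, \emph{Fast simulation of large-scale growth models}, Random Structures Algorithms \textbf{42} (2013).

\bibitem[H\"ag95]{Hag95} O.~H\"aggstr\"om, \emph{Random-cluster measures and uniform spanning trees}, Stochastic Process. Appl. \textbf{59} (1995).

\bibitem[HJL19]{HJL19} R.~Hough, D.~Jerison, and L.~Levine, \emph{Sandpiles on the square lattice}, Comm. Math. Phys. \textbf{367} (2019).

\bibitem[HLM+08]{HLM08} A.~E. Holroyd, L.~Levine, K.~M\'esz\'aros, Y.~Peres, J.~Propp, and D.~B. Wilson, \emph{Chip-firing and rotor-routing on directed graphs}, In and out of equilibrium 2, Birkh\"auser, 2008.

\bibitem[HP10]{HP10} A.~E. Holroyd and J.~Propp, \emph{Rotor walks and Markov chains}, Contemp. Math. \textbf{520} (2010).

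\bibitem[KW15]{KW15} R.~Kenyon and D.~B. Wilson, \emph{Spanning trees of graphs on surfaces and the intensity of loop-erased random walk on planar graphs}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[LL10]{LL10} G.~F. Lawler and V.~Limic, \emph{Random walk: a modern introduction}, Cambridge University Press, 2010.

\bibitem[LP09]{LP09} L.~Levine and Y.~Peres, \emph{Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile}, Potential Anal. \textbf{30} (2009).

\bibitem[LP17]{LP17} L.~Levine and Y.~Peres, \emph{Laplacian growth, sandpiles, and scaling limits}, Bull. Amer. Math. Soc. \textbf{54} (2017).

\bibitem[LSW90]{LSW90} D.~Lind, K.~Schmidt, and T.~Ward, \emph{Mahler measure and entropy for commuting automorphisms of compact groups}, Invent. Math. \textbf{101} (1990).

\bibitem[MD92]{MD92} S.~N. Majumdar and D.~Dhar, \emph{Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model}, Physica A \textbf{185} (1992).

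\bibitem[PDDK96]{PDDK96} V.~B. Priezzhev, D.~Dhar, A.~Dhar, and S.~Krishnamurthy, \emph{Eulerian walkers as a model of self-organized criticality}, Phys. Rev. Lett. \textbf{77} (1996).

\bibitem[Pem91]{Pem91} R.~Pemantle, \emph{Choosing a spanning tree for the integer lattice uniformly}, Ann. Probab. \textbf{19} (1991).

\bibitem[PPR11]{PPR11} V.~S. Poghosyan, V.~B. Priezzhev, and P.~Ruelle, \emph{Return probability for the loop-erased random walk and mean height in the Abelian sandpile model: a proof}, J. Stat. Mech. (2011).

\bibitem[PS13]{PS13} W.~Pegden and C.~K. Smart, \emph{Convergence of the Abelian sandpile}, Duke Math. J. \textbf{162} (2013).

\bibitem[She06]{She06} S.~Sheffield, \emph{Uniqueness of maximal entropy measure on essential spanning forests}, Ann. Probab. \textbf{34} (2006).

\bibitem[Sol98]{Sol98} R.~Solomyak, \emph{On coincidence of entropies for two classes of dynamical systems}, Ergodic Theory Dynam. Systems \textbf{18} (1998).

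\bibitem[SV09]{SV09} K.~Schmidt and E.~Verbitskiy, \emph{Abelian sandpiles and the harmonic model}, Comm. Math. Phys. \textbf{292} (2009).

\end{thebibliography}

\end{document}
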